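\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\begin{document}

\title{Ginibre statistics for random phases on a fixed expander}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
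We consider non-normal matrices with a bounded number of entries in each row. The positions and moduli of the entries are deterministic, and only their phases are random. We prove that if the underlying graph is an expander of logarithmic girth, then the eigenvalues near any point of the bulk converge to the Ginibre point process. The entries may depend holomorphically on the spectral parameter, and the intensity is given by an explicit variational formula.

As an application, we obtain explicit dynamical zeta functions, containing no randomness, whose poles along a vertical line have Ginibre statistics in the limit of large graphs. The proof follows the regularized log-determinant along a stochastic characteristic, and then removes the regularization by means of a hidden unitary symmetry.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Brown measure and local statistics}

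The eigenvalues of an $N\times N$ matrix $X$ are encoded in the function
\begin{equation}
S(z,\eta)=\log\det[(X-z)^{\ast}(X-z)+\eta^{2}].\label{Sintro}
\end{equation}
At $\eta=0$, its Laplacian in $z$ is $4\pi$ times the counting measure of the eigenvalues. If we divide by $N$ and let $N\to\infty$ before letting $\eta\to0$, we obtain instead the Brown measure of the limiting operator. Driver, Hall, and Kemp \cite{DHK} found that for Brownian motion on $\mathsf{GL}(N;\mathbb{C})$, the limit of $S/N$ solves a Hamilton--Jacobi equation. They computed the Brown measure by following its characteristics down to $\eta=0$.

Behind such a computation is the belief that the Brown measure describes the actual eigenvalues. On the macroscopic scale this has now been proved for their model \cite{BCKP}, for polynomials in GUE matrices \cite{CKMYZ}, and for random regular digraphs \cite{HH}. A much stronger belief concerns individual eigenvalues. Wherever the Brown measure has a positive density, the spectrum of a sufficiently chaotic operator without symmetries should look like that of the Ginibre ensemble. This is known for matrices with i.i.d.\ entries, by work of Tao and Vu \cite{TV}, Maltsev and Osman \cite{MO}, and Dubova and Yang \cite{DY}. Osman \cite{Osman} has treated sparse matrices with $N^{\eps}$ nonzero entries per row.

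\subsection{Matrices on a fixed graph}

The purpose of this paper is to prove Ginibre universality when each row has only a \emph{bounded} number of entries, placed on a \emph{deterministic} graph. As far as we know, no bulk universality theorem has been published for non-Hermitian matrices of bounded degree, even on a random graph. For deterministic sparse patterns, the macroscopic law is itself a subject of current work \cite{HS}.

In the Hermitian setting, bulk universality for random regular graphs of fixed degree was recently proved in \cite{OAI} and \cite{HHW}. The argument of He, Huang, and Wang \cite{HHW} rests on the randomness of the graph, through edge switchings and the entropy method of Backhausz and Szegedy \cite{BS}. Neither tool is available on a fixed graph.

\subsection{Connection to physics}

Grobe, Haake, and Sommers \cite{GHS} proposed that the complex spectra of chaotic dissipative systems have Ginibre statistics. This is a statement about individual systems rather than ensembles. Metric graphs are a standard testing ground for such statements \cite{KS}, and Gutkin and Osipov \cite{GO} have given nonrigorous evidence for universality on open graphs. As observed by Barra and Gaspard \cite{BG}, when the edge lengths are rationally independent, an average over the frequency equals an average over independent phases. A theorem that uses no randomness beyond the phases therefore applies to a deterministic system. Corollary \ref{zeta.cor} is a result of this kind.

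\subsection{Related methods}

We borrow several ideas. The characteristic in Section \ref{char.sec} is a finite-$N$ analog of those in \cite{DHK}; stochastic characteristics were used for local laws in \cite{HL,vSW}. Nonbacktracking amplitudes are a standard tool in quantum ergodicity on graphs \cite{AS}, and local resampling is central to \cite{BHY,HY}. Haagerup and Schultz \cite{HaS} discovered that the regularization in (\ref{Sintro}) corresponds to adding a quotient of two circular elements. Finally, the passage from fourth moments of eigenvectors to a loop equation, and from there to universality, appears for Hermitian matrices in \cite{HHW}, building on Bourgade and Huang \cite{BH}. Our proof of the fourth-moment estimate and our loop equation are different from theirs.

\section{Statement of main results}

\subsection{The universality theorem}

Fix $\delta>0$. For each $N$ in an infinite set, let $\mathcal{G}$ be a simple bipartite graph with vertex set $\cV=\cV_{+}\sqcup\cV_{-}$, where $|\cV_{\pm}|=N$. We write edges as $e=(x,y)$ with $x\in\cV_{+}$ and $y\in\cV_{-}$. Each edge carries a function $w_{e}$.

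\begin{assumption}\label{main.ass}\

\begin{enumerate}
\item Every vertex has degree at least $3$, the girth is at least $\delta\log N$, and every set $\mathcal{A}$ of at most $N$ vertices has at least $\delta|\mathcal{A}|$ boundary edges.
\item Each $w_{e}$ is holomorphic and bounded by $1/\delta$ on $\{|z|<\delta\}$.
\item\label{bulk.point} We have $|w_{e}(0)|^{2}=p_{e}(1-p_{e})$, where $p_{e}\geq\delta$ and $\sum_{e\ni v}p_{e}=1$ for every vertex $v$.
\end{enumerate}
\end{assumption}

Point \ref{bulk.point} says that $z=0$ lies in the bulk; see Section \ref{structure.sec}. It bounds the degrees by $1/\delta$. Let the $\theta_{e}$ be independent and uniform on the circle, and let $H(z)$ be the $\cV_{+}\times\cV_{-}$ matrix with entries
\[
H(z)_{e}=e^{i\theta_{e}}w_{e}(z)
\]
on the edges and zero elsewhere. Let $\mathcal{Z}$ be the space of complex functions $\xi$ on the edges with $\sum_{e\ni v}\xi_{e}=0$ for all $v$, and put
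\begin{equation}
\kappa_{N}=\frac{1}{N}\max_{\xi\in\mathcal{Z}}\sum_{e}\left(2\re(\beta_{e}\bar{\xi}_{e})-a_{e}|\xi_{e}|^{2}\right),\quad\beta_{e}=\frac{w_{e}^{\prime}(0)}{w_{e}(0)},\quad a_{e}=\frac{1-2p_{e}}{p_{e}(1-p_{e})}.\label{kappa}
\end{equation}
The \textbf{Ginibre process} is the determinantal point process on $\mathbb{C}$ with kernel $\pi^{-1}\exp(\zeta\bar{\zeta}^{\prime}-|\zeta|^{2}/2-|\zeta^{\prime}|^{2}/2)$.

\begin{theorem}\label{main.thm}
Suppose that Assumption \ref{main.ass} holds and that $\kappa_{N}\geq\delta$. Let $z_{j}$ be the zeros of $\det H(z)$. Then as $N\to\infty$, the point process $\{\sqrt{\kappa_{N}N}\,z_{j}\}$ converges in law, for the vague topology, to the Ginibre process.
\end{theorem}

There is no averaging over the location in the spectrum. We do not treat the spectral edge, and the proof uses the uniform distribution of the phases in an essential way.

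\subsection{Two applications}

Fix $d\geq2$. Let $\mathcal{D}_{N}$ be a digraph on $N$ vertices with all in- and out-degrees equal to $d$. Assume that the underlying $2d$-regular graphs are expanders with girth at least a constant times $\log N$.

\begin{corollary}\label{digraph.cor}
Let $X$ be the adjacency matrix of $\mathcal{D}_{N}$ with its entries multiplied by independent uniform phases, and let $\lambda_{j}$ be its eigenvalues. If $0<|z_{0}|<\sqrt{d}$, then $\{\sqrt{\kappa N}(\lambda_{j}-z_{0})\}$ converges in law to the Ginibre process, where
\[
\kappa=\frac{d^{2}(d-1)}{(d^{2}-|z_{0}|^{2})^{2}}.
\]
\end{corollary}

Here $\kappa/\pi$ is the oriented Kesten--McKay density, that is, the density of the Brown measure of a sum of $d$ free Haar unitaries \cite{HaL}.

\begin{proof}
Multiplying the rows of $X-z_{0}-z$ by independent uniform phases gives all of its nonzero entries independent phases. Contracting the diagonal edges of its bipartite graph gives back $\mathcal{D}_{N}$, so the girth and expansion conditions hold. Assign
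\[
p_{0}=\frac{(d-1)|z_{0}|^{2}}{d^{2}-|z_{0}|^{2}}
\]
to the diagonal edges and $p_{1}=(1-p_{0})/d$ to the others. Then $p_{0}(1-p_{0})=|z_{0}|^{2}p_{1}(1-p_{1})$, so Point \ref{bulk.point} holds after multiplication by a constant. The maximizer in (\ref{kappa}) is $\xi_{0}=z_{0}^{-1}/(a_{0}+a_{1}/d)$ and $\xi_{1}=-\xi_{0}/d$. Since $a_{0}+a_{1}/d$ is the derivative of $\log|z_{0}|^{2}$ with respect to $p_{0}$, we get $\kappa_{N}=\partial p_{0}/\partial|z_{0}|^{2}=\kappa$.
\end{proof}

Now give the arcs of $\mathcal{D}_{N}$ rationally independent lengths $\ell_{uv}\in[\delta,1/\delta]$. The unit-speed flow along the directed paths has the Ruelle zeta function
\[
\zeta_{N}(s)=\prod_{\gamma}(1-e^{-s\ell(\gamma)})^{-1}=\frac{1}{\det(1-M(s))}.
\]
The product is over primitive periodic orbits, and $M(s)$ has entry $e^{-s\ell_{uv}}$ on each arc.

\begin{corollary}\label{zeta.cor}
Let $s_{j}$ be the poles of $\zeta_{N}$ and let $t$ be uniform in $[0,T]$. There are numbers $\kappa_{N}$, bounded above and below and given by (\ref{kappa}), such that $\{\sqrt{\kappa_{N}N}(s_{j}-it)\}$ converges in law to the Ginibre process as $T\to\infty$ and then $N\to\infty$.
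\end{corollary}

\begin{proof}
By the theorems of Weyl and Hurwitz, the limit $T\to\infty$ replaces the factors $e^{-it\ell_{uv}}$ by independent uniform phases. We then use the $p_{e}$ of the preceding proof with $z_{0}=1$. Now $\beta_{e}=-\ell_{e}$ on the arcs and $\beta_{e}=0$ on the diagonal. Taking $\xi$ to be a small negative constant on the arcs shows that $\kappa_{N}$ is bounded below.
\end{proof}

For an explicit example, take the Cayley digraph of $\mathsf{SL}(2;\mathbb{F}_{q})$, $q$ prime, with generators $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. The girth bound is due to Margulis \cite{Mar}, and expansion follows from Selberg's theorem \cite{Lub}. The $j$th length may be taken to be $1$ plus the fractional part of the square root of the $j$th prime.

\subsection{The structure of the formula\label{structure.sec}}

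Rescaling the rows and columns of $H$ does not move the zeros. Point \ref{bulk.point} can be achieved by such a rescaling exactly when the functional
\[
\sum_{e}\left(p_{e}\log\frac{|w_{e}(z)|^{2}}{p_{e}}+(1-p_{e})\log(1-p_{e})\right)
\]
on doubly stochastic $p$ has, at $z=0$, a critical point with all $p_{e}\geq\delta$. This functional is concave, and its maximum is the logarithm of the Bethe permanent \cite{Von}. Formula (\ref{kappa}) computes $N^{-1}\partial_{z}\partial_{\bar{z}}$ of that maximum. We need only the following form of the concavity.

\begin{lemma}\label{xi.lem}
The maximizer in (\ref{kappa}) exists and satisfies $\sum_{e}\xi_{e}\bar{\beta}_{e}=\kappa_{N}N$ and $a_{e}\xi_{e}=\beta_{e}+\mu_{x}+\mu_{y}$, where $\xi$ and $\mu$ have $\ell^{2}$ norms $O(\sqrt{N})$. In particular, $\kappa_{N}=O(1)$.
\end{lemma}

\begin{proof}
We claim that $\sum_{e\ni v}a_{e}|\xi_{e}|^{2}$ is positive definite on $\{\sum_{e\ni v}\xi_{e}=0\}$. This is clear unless one edge $e_{0}$ has $p_{e_{0}}>1/2$. In that case, Cauchy--Schwarz reduces the claim to $\sum_{e\neq e_{0}}1/a_{e}<1/|a_{e_{0}}|$, which holds because $p(1-p)/(1-2p)$ is strictly superadditive on $(0,1/2)$. By compactness, the positivity is uniform. This bounds $\xi$, and the two identities are the Euler--Lagrange equations. The bound on a suitable choice of $\mu$ is the Poincar\'{e} inequality on $\mathcal{G}$, applied to the function equal to $\pm\mu$ on $\cV_{\pm}$.
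\end{proof}

\subsection{Deriving the result}

We now write $S(z,\eta)=\log\det[H(z)^{\ast}H(z)+\eta^{2}]$. After proving a local law in Section \ref{local.sec}, we show in Section \ref{char.sec} that $\partial_{z}\partial_{\bar{z}}S$ is nearly conserved along a characteristic. It therefore stays close to $\kappa_{N}N$ down to $\eta=N^{-1+\eps}$.

A \textbf{spherical matrix} is a quotient $\cC=\Xi_{0}^{-1}\Xi_{1}$ of independent square matrices with i.i.d.\ standard complex Gaussian entries. Our information about $S$ determines the local zeros of $\det(H(z)+\eta\cC)$, and we show in Section \ref{cauchy.sec} that they have Ginibre statistics. Theorem \ref{main.thm} then follows from the next result, which says that the added noise cannot be detected.

\begin{theorem}\label{compare.thm}
Suppose that Assumption \ref{main.ass} holds. Let $\eps>0$ be sufficiently small, let $\eta=N^{-1+\eps}$, and let $\tilde{z}_{j}$ be the zeros of $\det(H(z)+\eta\cC)$, with $\cC$ spherical and independent of $H$. For real $\psi\in C_{c}^{\infty}(\mathbb{C})$ and $\varphi\in C_{c}^{\infty}(\mathbb{R})$, we have
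\[
\E\varphi\Big(\sum_{j}\psi(\sqrt{N}z_{j})\Big)-\E\varphi\Big(\sum_{j}\psi(\sqrt{N}\tilde{z}_{j})\Big)\to0.
\]
\end{theorem}

The proof, in Section \ref{zero.sec}, is an integration by parts in the phases. Its main input is that the singular vectors for small singular values have Gaussian fourth moments (Section \ref{fourth.sec}).

We use the following conventions. We write $\|\cdot\|_{q}$ for the unnormalized Schatten norms. The positive constants $c$ and $C$, when they occur in exponents, depend only on $\delta$ and \emph{not} on $\eps$. An event is \emph{overwhelming} if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec Y$ if $|X|\leq N^{\tau}Y$ is overwhelming for every $\tau>0$. For $\eta\geq1/N$, our resolvents and their derivatives are polynomially bounded. Such estimates therefore hold simultaneously in all parameters, by a net argument, and may be used inside expectations. By shifting the phases, we assume that $w_{e}(0)>0$.

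\section{The local law\label{local.sec}}

Let $J=\pm1$ on $\cV_{\pm}$. For a $\cV_{+}\times\cV_{-}$ matrix $H$ and $\eta>0$, define
\[
\bA=\begin{pmatrix}0&H\\-H^{\ast}&0\end{pmatrix},\qquad G=(\eta+\bA)^{-1}=\begin{pmatrix}L&-\Gamma^{\ast}\\\Gamma&R\end{pmatrix}.
\]
Thus $L=\eta(HH^{\ast}+\eta^{2})^{-1}$, $R=\eta(H^{\ast}H+\eta^{2})^{-1}$, and $\Gamma=H^{\ast}(HH^{\ast}+\eta^{2})^{-1}$. We have
\begin{equation}
G^{\ast}=JGJ,\quad\Tr JG=0,\quad\bR:=L\oplus R=\tfrac{1}{2}(G+G^{\ast})=\eta GG^{\ast}=\eta G^{\ast}G.\label{ward}
\end{equation}
For $e=(x,y)$, put $\pi_{e}=(1-\eta)p_{e}$, $\omega_{xy}=e^{i\theta_{e}}$, $\omega_{yx}=-e^{-i\theta_{e}}$, and $q_{e}=H_{e}G_{yx}$.

Let $r=\lfloor\frac{1}{4}\delta\log N\rfloor$. If $u,v$ are joined by a geodesic $u=u_{0},\ldots,u_{j}=v$ with $j\leq r$, let $G_{uv}^{0}$ be the product of the factors $-\omega_{u_{i}u_{i+1}}\sqrt{\pi/(1-\pi)}$ along it. Otherwise let $G_{uv}^{0}=0$. In particular, $G_{vv}^{0}=1$. For adjacent edges we have $\pi_{f}/(1-\pi_{e})\leq\rho:=1-\delta$, so that $|G_{uv}^{0}|\lesssim\rho^{\operatorname{dist}(u,v)/2}$.

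\begin{theorem}\label{local.thm}
There is $c_{0}\in(0,1/4)$, depending only on $\delta$, with the following property. Let $N^{-1+\eps}\leq\eta\leq1$, and let $H$ be supported on the edges with $H_{e}=e^{i\theta_{e}}(\sqrt{\pi_{e}(1-\pi_{e})}+\nu_{e})$. Assume that the $\nu_{e}$ are deterministic and $|\nu_{e}|\leq\nu\lesssim N^{-c_{0}/2}$. Then with $\Lambda=(N\eta)^{-1/2}+N^{-c_{0}}$,
\begin{equation}
G_{uv}-G_{uv}^{0}\prec\Lambda+\nu,\qquad q_{e}(1-q_{e})-|H_{e}|^{2}G_{xx}G_{yy}\prec\Lambda+\nu^{2}.\label{localLaw}
\end{equation}
\end{theorem}

\subsection{Incoming amplitudes}

For a function $g$ on $\cV$ and a directed edge $e=(u\to v)$, with tail $u$ and head $v$, define
\begin{equation}
b(e)=\sqrt{1-\pi_{e}}\,g(u)+\sqrt{\pi_{e}}\,\omega_{uv}\,g(v).\label{amplitude}
\end{equation}
The two amplitudes on an edge are a unitary transform of $(g(u),g(v))$. If $g=Gh$, direct substitution gives
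\begin{equation}
b(e)=\sum_{f}B(e,f)b(f)+O\Big(|h(u)|+\nu\max_{u^{\prime}\sim u}|g(u^{\prime})|\Big).\label{recursion}
\end{equation}
Here $B(e,f)=-\omega_{uu^{\prime}}\sqrt{\pi_{f}/(1-\pi_{e})}$ if $f=(u^{\prime}\to u)$ with $u^{\prime}\neq v$, and $B(e,f)=0$ otherwise. The edges reached from $e$ in $j$ such steps form \emph{level $j$ behind $e$}. We say that a vertex is \emph{behind $e$} if it is the tail of an edge of level less than $r$.

The matrix $P(e,f)=|B(e,f)|^{2}$ has row sums at most $1-\eta$. It is bounded entrywise by its value $P_{0}$ at $\eta=0$, and $P=P_{0}+O(\eta)$. The matrix $P_{0}$ is stochastic, has the stationary measure $p_{e}(1-p_{e})$, and exchanges the two classes of directed edges, those with head in $\cV_{+}$ and those with head in $\cV_{-}$.

\begin{lemma}\label{mixing.lem}
On each class, $P_{0}^{2}$ has norm at most $1-c$ on the mean-zero functions in $L^{2}$ of the stationary measure.
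\end{lemma}

\begin{proof}
The chain $P_{0}^{2}(P_{0}^{2})^{\ast}$ is reversible and positive semidefinite. Since degrees are at least $3$, it moves from $(u\to v)$ to $(\tilde{u}\to\tilde{v})$ with probability at least $c$ whenever $u$ and $\tilde{u}$ have a common neighbor other than $v$ and $\tilde{v}$. It thus connects, in at most three steps, any two edges whose tails are equal or at distance two. It therefore inherits a positive Cheeger constant from $\mathcal{G}$, and Cheeger's inequality applies.
\end{proof}

Let $b_{w}$ denote the amplitudes of the column $G_{\cdot w}$. Our control parameter is
\[
\Theta=\max\left\{|G_{vv}-1|,\ |b_{w}(e)|\ :\ v\in\cV,\ w\text{ not behind }e\right\}.
\]
Solving (\ref{amplitude}) for $g(u)$ successively along a geodesic from $w$ gives
\begin{equation}
|G_{uw}-G_{uw}^{0}|\lesssim\Theta\label{allEntries}
\end{equation}
when $\operatorname{dist}(u,w)\leq r$. For larger distances, (\ref{allEntries}) holds because both amplitudes on any edge at $u$ are at most $\Theta$.

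\begin{lemma}\label{resample.lem}
Let $g=Gh$, where $h$ takes values in a Hilbert space and may depend on the phases. Fix $e$ and $1\leq j\leq r/8$. Resample the phases at level $j$ behind $e$, and denote the new quantities by primes. Let $I$ be the set of tails at levels $0,\ldots,j$, and let $W$ consist of $I$ and its neighbors. Put $m_{e}=\max_{W}|g|$, and let $\mathfrak{h}_{e}$ bound $|h|$ and $|h^{\prime}|$ on $I$ and $|G(h-h^{\prime})|$ on $W$.

For a sufficiently large $C$, if $C^{j}(\Theta+\nu)\leq1$, then $\max_{W}|g^{\prime}|\leq C^{j}(m_{e}+\mathfrak{h}_{e})$ and
\begin{equation}
b(e)=\sum_{f}B^{j}(e,f)b^{\prime}(f)+O(\mathfrak{e}),\qquad b^{\prime}(f)=b(f)+O(\mathfrak{e})\text{ at level }j,\label{resample}
\end{equation}
where $\mathfrak{e}=C^{j}((\Theta+\nu)m_{e}+\mathfrak{h}_{e})$.
\end{lemma}

\begin{proof}
Let $m^{\prime}=\max_{W}|g^{\prime}|$. We have
\begin{equation}
g-g^{\prime}=G(\bA^{\prime}-\bA)g^{\prime}+G(h-h^{\prime}).\label{change}
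\end{equation}
The edges entering the tree $I$ are those of level $j+1$ and the reverse of $e$. By the girth condition, no endpoint of a resampled edge is behind any of them. On these edges, therefore, $|b-b^{\prime}|\leq C_{1}^{j}(\Theta m^{\prime}+\mathfrak{h}_{e})$. By (\ref{recursion}), the entering amplitudes determine $g^{\prime}$ on $W$ up to the source terms, so
\[
m^{\prime}\leq C_{2}^{j}(m_{e}+(\Theta+\nu)m^{\prime}+\mathfrak{h}_{e}).
\]
This bounds $m^{\prime}$. One step of (\ref{recursion}), whose coefficients were not resampled, gives the second part of (\ref{resample}). A further $j$ steps give the first.
\end{proof}

The same proof applies if we simultaneously resample a level behind the reverse of $e$, with $I$ and $W$ enlarged accordingly.

The coefficient $B^{j}(e,f)$ contains the factor $e^{\pm i\theta_{f}}$, and the $b^{\prime}(f)$ are independent of the original phases at level $j$. Hoeffding's inequality in Hilbert space \cite{Pin} therefore gives, with overwhelming probability,
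\[
|b(e)|^{2}\lesssim(\log N)^{3}\Big(\sum_{f}P^{j}(e,f)|b(f)|^{2}+\mathfrak{e}^{2}\Big)
\]
whenever $C^{j}(\Theta+\nu)\leq1$. Take $j=\lceil\tau\log N\rceil$ with $\tau$ small, and iterate $O(1/\tau)$ times. After that, Lemma \ref{mixing.lem} bounds the entries of the power of $P$ by $C/N$. We conclude that
\begin{equation}
|b(e)|^{2}\lesssim N^{C\tau}\Big(\frac{1}{N}\sum_{v}|g(v)|^{2}+\max_{i\geq0}\sum_{f}P^{i}(e,f)\big((\Theta+\nu)^{2}m_{f}^{2}+\mathfrak{h}_{f}^{2}\big)\Big).\label{spread}
\end{equation}

\subsection{Proof of the local law}

\begin{proof}[Proof of Theorem \ref{local.thm}]
Let $\Theta_{0}=N^{\tau_{0}}(\Lambda+\nu)$ with $\tau_{0}$ small. We work on the event $\Theta\leq\Theta_{0}$ and improve this bound. Let $G_{uw}^{(v)}=G_{uw}-G_{uv}G_{vw}/G_{vv}$ be the resolvent with the vertex $v$ removed. Let $\gamma$ be the maximum of $|G_{uw}^{(v)}|$ over all $e=(u\to v)$ and all $w$ not behind $e$. We first claim that
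\begin{equation}
\gamma\prec\Lambda+\Theta_{0}^{2}.\label{gamma}
\end{equation}

Apply (\ref{spread}) to $h=\delta_{w}-\lambda\delta_{v}$. By a net argument in $\lambda$, we may take $\lambda=G_{vw}/G_{vv}$. Then $g=G_{\cdot w}^{(v)}$, $g(v)=0$, and $b(e)=\sqrt{1-\pi_{e}}\,G_{uw}^{(v)}$. By (\ref{ward}), the first term in (\ref{spread}) is $O(1/N\eta)$.

Suppose $i\leq r/2$. Then $\mathfrak{h}_{f}=0$ at level $i$. On every edge of level at most $3r/4$ we have $|b|\lesssim\Theta+\rho^{r/8}$, because $v$ is not behind that edge, and $w$ is either not behind it or at distance at least $r/4$. Solving (\ref{amplitude}) outward from $v$ gives $m_{f}\lesssim\Theta+\rho^{r/8}$.

Suppose $i>r/2$. Then $P^{i}(e,f)\lesssim\rho^{r/2}$ by the girth condition. At most $C^{r^{\prime}+j}$ edges lie within distance $r^{\prime}+j$ of $\{v,w\}$, and for these $m_{f}+\mathfrak{h}_{f}=O(1)$. For all others, $\mathfrak{h}_{f}=0$ and $m_{f}\lesssim\Theta+\rho^{r^{\prime}/2}$. Taking $r^{\prime}$ to be a small multiple of $r$, and then $\tau$ arbitrarily small, proves (\ref{gamma}) for some $c_{0}$ depending only on $\delta$.

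Next write $G_{uu}^{(v)}=(1+\sigma(e))/(1-\pi_{e})$ for $e=(u\to v)$, so that $\sigma=O(\Theta)$ by (\ref{allEntries}). The Schur complement formula gives
\begin{equation}
\begin{aligned}
1/G_{vv}&=\eta+\sum_{u}|\bA_{uv}|^{2}G_{uu}^{(v)}+O(\gamma),\\
1/G_{uu}^{(v)}&=\eta+\sum_{u^{\prime}\neq v}|\bA_{uu^{\prime}}|^{2}G_{u^{\prime}u^{\prime}}^{(u)}+O(\gamma),\\
G_{uv}&=-G_{vv}G_{uu}^{(v)}\bA_{uv}+O(\gamma).
\end{aligned}\label{schur}
\end{equation}
Let $\mathfrak{r}=\gamma+\nu+\Theta^{2}$. The first two equations say that
\[
G_{vv}=1-\sum_{u}\pi_{uv}\sigma(u\to v)+O(\mathfrak{r}),\qquad(1+P)\sigma=O(\mathfrak{r}).
\]
We claim that $\max|\sigma|\lesssim(\log N)^{2}\mathfrak{r}$. For $\eta\geq(\log N)^{-2}$, this follows from the row sums of $P$. For smaller $\eta$, put $\tilde{\sigma}(u\to v)=J_{vv}\sigma(u\to v)$, so that $\tilde{\sigma}=P_{0}\tilde{\sigma}+O(\mathfrak{r}+\eta\max|\sigma|)$. Iterate $C\log N$ times and average over two consecutive times. By Lemma \ref{mixing.lem}, $\tilde{\sigma}$ is constant up to $O(\mathfrak{r}\log N)+o(\max|\sigma|)$. The identity $\Tr JG=0$ gives $\sum_{e}\pi_{e}\tilde{\sigma}(e)=O(N\mathfrak{r})$, which bounds the constant and proves the claim.

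The third equation in (\ref{schur}) now gives $b_{v}(u\to v)\prec\mathfrak{r}$. For $e=(u\to v)$ and any $w$,
\[
b_{w}(e)=b_{v}(e)G_{vw}/G_{vv}+\sqrt{1-\pi_{e}}\,G_{uw}^{(v)}.
\]
Hence $\Theta\prec\Lambda+\nu$ on the event $\Theta\leq\Theta_{0}$.

Finally, vary $\eta$ from $1$ down to its given value, keeping the $\theta_{e}$, the $\nu_{e}$, and $\Theta_{0}$ fixed. At $\eta=1$ we have $\Theta=O(\nu)$, so by continuity $\Theta$ never reaches $\Theta_{0}$. This proves the first estimate in (\ref{localLaw}), and (\ref{gamma}) becomes $\gamma\prec\Lambda+\nu^{2}$. By (\ref{schur}), we have $q_{e}=|H_{e}|^{2}G_{xx}^{(y)}G_{yy}+O(\gamma)$ and $1-q_{e}=G_{xx}/G_{xx}^{(y)}+O(\gamma)$. Multiplying these gives the second estimate.
\end{proof}

We call $H(z)$ \textbf{admissible} if it arises from Assumption \ref{main.ass}, except that each $w_{e}$ may be multiplied by a positive constant $1+O(N^{-1/4})$. For admissible $H$, $|z|\lesssim N^{-c_{0}}$, and $N^{-1+\eps}\leq\eta\lesssim N^{-1/4}$, Theorem \ref{local.thm} applies with $\nu\lesssim\Lambda$. In particular, with overwhelming probability,
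\begin{equation}
\bR_{vv}\lesssim1,\qquad\|G\|_{2}^{2}\lesssim N/\eta,\qquad\#\{\text{singular values of }H\text{ below }\eta\}\lesssim N\eta.\label{count}
\end{equation}

\section{The method of characteristics\label{char.sec}}

Let $\bF=\partial_{z}\bA$, whose only nonzero block is $H^{\prime}(z)$, and define
\[
K=\partial_{z}\partial_{\bar{z}}S=\Tr\bR\bF\bR\bF^{\ast},\qquad K_{2}=\Tr(\bR\bF\bR\bF^{\ast})^{2}.
\]
The quantity $K$ will fix the intensity of the zeros. The smallness of $K_{2}$ will say that no single direction carries a visible part of it.

\begin{theorem}\label{K.thm}
Let $H$ be admissible and $N^{-1+\eps}\leq\eta\leq N^{-1/4}$. There is $\eps^{\prime}>0$ such that, uniformly for $|z|\leq N^{-c_{0}}$,
\[
K-\kappa_{N}N\prec N^{1-\eps^{\prime}},\qquad\E K_{2}\lesssim N^{2}(N\eta)^{-c}.
\]
\end{theorem}

The matrix $\partial_{z}(\eta G)=-\eta G\bF G$ has the same singular values as $\bR^{1/2}\bF\bR^{1/2}$, and similarly for $\partial_{\bar{z}}$. Integrating along a segment, we obtain for $z,z^{\prime}=O(N^{-1/2})$
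\begin{equation}
\|\eta G(z)-\eta G(z^{\prime})\|_{2}\lesssim\sqrt{N}|z-z^{\prime}|,\qquad\E\|\eta G(z)-\eta G(z^{\prime})\|_{4}\lesssim(N\eta)^{-c},\label{twoPoint}
\end{equation}
the first bound holding with overwhelming probability.

\subsection{Setting up the flow}

Call the given value of the regularization $\eta_{\ast}$, and let $\eta=\eta_{0}-t$ decrease from some $\eta_{0}\leq1/2$ to $\eta_{\ast}$. Starting from uniform phases, let the $\theta_{e}$ perform independent Brownian motions,
\[
d\theta_{e}=\sqrt{\alpha_{e}}\,dW_{e},\qquad\alpha_{e}=\frac{1}{(1-\eta)(1-\pi_{e})}.
\]
At the same time, multiply $w_{e}$ by the factor $\sqrt{\pi_{e}(1-\pi_{e})}$ divided by its value at $\eta_{\ast}$. The phases remain uniform, and the flow ends at a matrix with the law of $H$. For $|z|\lesssim N^{-c_{0}}$, Theorem \ref{local.thm} applies at each time with $\nu\lesssim\Lambda$.

Let $\bA_{e}$ be the part of $\bA$ on the edge $e$, and let $\dot{\bA}_{e}=iJ\bA_{e}$ be its derivative in $\theta_{e}$.

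\begin{lemma}\label{sde.lem}
For $|z|\lesssim N^{-c_{0}}$, we have
\begin{equation}
dG=GEG\,dt-\sum_{e}\sqrt{\alpha_{e}}\,G\dot{\bA}_{e}G\,dW_{e},\quad E=1+\sum_{e}\alpha_{e}(\pi_{e}\bA_{e}+\dot{\bA}_{e}G\dot{\bA}_{e}),\label{sde}
\end{equation}
and $\|E\|\prec\Lambda$. The drift of $\bR$ lies between $\pm\|E\|\bR/\eta$.
\end{lemma}

\begin{proof}
The logarithmic time derivative of the factor multiplying $w_{e}$ is $\alpha_{e}(1-2\pi_{e})/2$. The drift of $\bA_{e}$ is thus $-\alpha_{e}\pi_{e}\bA_{e}$, and (\ref{sde}) is It\^{o}'s formula. Up to errors $\prec\Lambda$, we have on the two endpoints of $e$
\[
G=1-\frac{\bA_{e}}{1-\pi_{e}},\quad\bA_{e}^{2}=-\pi_{e}(1-\pi_{e}),\quad\dot{\bA}_{e}G\dot{\bA}_{e}=-\pi_{e}(1-\pi_{e})-\pi_{e}\bA_{e}.
\]
Since $\alpha_{e}\pi_{e}(1-\pi_{e})=p_{e}$ sums to $1$ at each vertex, the leading terms in $E$ cancel. The matrix $E$ has boundedly many entries in each row and column, so $\|E\|\prec\Lambda$. The last claim follows from (\ref{ward}).
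\end{proof}

\subsection{Bounds on the derivatives}

Define
\[
\sX=\max_{\operatorname{dist}(u,v)\leq r}|\nabla_{z}G_{uv}|,\qquad\sY=\max_{v}\big(|\delta_{v}^{\ast}G\bF\bR^{1/2}|^{2}+|\delta_{v}^{\ast}G\bF^{\ast}\bR^{1/2}|^{2}\big).
\]

\begin{lemma}\label{XY.lem}
Let $M\geq1$. Suppose that at a given time $K\prec MN$ on a disk about $0$ of radius $O(N^{-c_{0}})$. Then after decreasing the radius by $O(\Lambda\eta^{1/4})$,
\[
\sY\prec M/\eta,\qquad\sX^{2}\prec M\Lambda/\eta+\eta^{-1/2}.
\]
\end{lemma}

\begin{proof}
Apply (\ref{spread}) with $h(v)$ equal to row $v$ of $\sqrt{\eta}\,\bF G$. These rows have norm $O(1)$ by (\ref{ward}), and
\[
G(h-h^{\prime})=\big(G\bF G(\bA^{\prime}-\bA)+G(\bF-\bF^{\prime})\big)\sqrt{\eta}\,G^{\prime}.
\]
We may thus take $\mathfrak{h}_{f}=C^{j}(1+\sX)$. Moreover, $\sum_{v}|g(v)|^{2}=K/\eta$. The same holds with $\bF^{\ast}$ in place of $\bF$. After absorbing the term $\Lambda^{2}\sY$, we get $\sY\prec M/\eta+\sX^{2}$.

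On the other hand, $\partial_{z}\partial_{\bar{z}}G=-G\bF\bR\bF^{\ast}G-G\bF^{\ast}\bR\bF G$ has entries $O(\sY)$. The function $G_{uv}-G_{uv}^{0}$ is $\prec\Lambda$, and $G^{0}$ does not depend on $z$. The interior gradient estimate on a disk of radius $\varrho$ gives $\sX\prec\Lambda/\varrho+\varrho\sup\sY$. Optimizing over $\varrho\leq\Lambda\eta^{1/4}$ yields
\[
\sX^{2}\prec\eta^{-1/2}+\Lambda\sup\sY,
\]
with the supremum over points within $\Lambda\eta^{1/4}$. Since $\sY\lesssim\eta^{-3}$, a bounded number of iterations of the two inequalities proves the lemma.
\end{proof}

\subsection{Conservation of $K$}

\begin{proof}[Proof of Theorem \ref{K.thm}]
We start the flow at $\eta_{0}=N^{-c_{0}/8}$ and first compute the initial value of $K$. Let $|z|\leq2\nu$ with $\nu=N^{-c_{0}/2}$. Put $\hat{q}_{e}=q_{e}-\pi_{e}$ and $\hat{G}_{v}=G_{vv}-1$, both $\prec\nu$. Linearizing (\ref{localLaw}), and using the diagonal of $(\eta+\bA)G=G(\eta+\bA)=1$, we find
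\[
a_{e}\hat{q}_{e}-2\re(z\beta_{e})-\hat{G}_{x}-\hat{G}_{y}\prec\eta_{0}\nu,\qquad\sum_{e\ni v}\hat{q}_{e}\prec\eta_{0}\nu.
\]
Multiply the first relation by $\xi_{e}$ and sum. Lemma \ref{xi.lem} gives
\[
\sum_{e}\beta_{e}\hat{q}_{e}-\sum_{e}2\xi_{e}\re(z\beta_{e})\prec N\eta_{0}\nu.
\]
The left-hand side has second derivatives $O(N\eta_{0}^{-3})$, so for $|z|\leq\nu$ its gradient is $\prec N(\eta_{0}+\nu\eta_{0}^{-3})\lesssim N\eta_{0}$. Since $\partial_{z}S=\sum_{e}(w_{e}^{\prime}/w_{e})q_{e}$, it follows that $K-\kappa_{N}N\prec N\eta_{0}$ initially. Also, $K_{2}\lesssim N\eta_{0}^{-4}$ initially.

We now apply It\^{o}'s formula to $K_{l}$ for $l=1,2$, where $K_{1}=K$. By Lemma \ref{sde.lem}, the drift of $\bR$ contributes $\prec\Lambda K_{l}/\eta$. The drift of $\bF$ has bounded operator norm, so it contributes $\lesssim\|\bR\|_{2}K^{l-1/2}\lesssim\sqrt{N/\eta}\,K^{l-1/2}$.

Each derivative in $\theta_{e}$ inserts a matrix supported on $e$, which cuts the trace. The result is a sum of products of entries, at the endpoints of $e$, of words $G\bF\bR\bF^{\ast}\cdots G$, up to factors of $J$. If such a word contains $n$ factors $\bF$ or $\bF^{\ast}$, its entries are $O(1)$ for $n=0$, $O(\sX)$ for $n=1$, and $O(\sY K^{(n-2)/2})$ for $n\geq2$. Therefore
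\begin{align*}
|\text{drift of }K|&\prec\Lambda K/\eta+\sqrt{NK/\eta}+N(1+\sX)^{2},\\
d\langle K\rangle/dt&\lesssim N(\sX+\sY)^{2},\\
|\text{drift of }K_{2}|&\prec\Lambda K^{2}/\eta+\sqrt{NK^{3}/\eta}+N(1+\sX^{2}+\sY)^{2}+N(1+\sX)\sY\sqrt{K}.
\end{align*}

Suppose we know that $K\prec N$ down to some level $\eta_{1}$, and let $N^{-\tau}\eta_{1}\leq\eta\leq\eta_{1}$. For the same phases, the matrices $\eta+\bA$ at the two levels differ by $O(\eta_{1})$. Hence $\bR$ at level $\eta$ is at most $CN^{\tau}$ times $\bR$ at level $\eta_{1}$, and $K\prec N^{1+2\tau}$ at level $\eta$. This is a statement about uniform phases, so it holds along the flow. Lemma \ref{XY.lem} and the Burkholder--Davis--Gundy inequality then give
\[
K-\kappa_{N}N\prec N^{1+2\tau}(\Lambda+\sqrt{\eta_{0}}).
\]
If $\tau$ is small in terms of $\eps$, this restores the bound $K\prec N$. After boundedly many steps we reach $\eta_{\ast}$. If we start with the disk $|z|\leq2N^{-c_{0}}$, the total loss of radius is $o(N^{-c_{0}})$.

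We may now use Lemma \ref{XY.lem} with $M=1$ at all times. The drift of $K_{2}$ then integrates to $\prec N^{2}((N\eta_{\ast})^{-1/2}+\sqrt{\eta_{0}})$, which gives the second claim.
\end{proof}

\section{Fourth moments of singular vectors\label{fourth.sec}}

Throughout this section, $H$ is admissible and $z,z^{\prime}=O(N^{-1/2})$. For $\cV_{+}\times\cV_{-}$ matrices $Y$ and $Y^{\prime}$, define
\[
\cK_{1}(Y,Y^{\prime})=N\sum_{e}p_{e}Y_{e}\overline{Y_{e}^{\prime}}-\Tr YY^{\prime\ast},\qquad\cK_{2}(Y,Y^{\prime})=N\sum_{e}p_{e}e^{-2i\theta_{e}}Y_{e}Y_{e}^{\prime}.
\]
These forms measure the difference between moving the phases and moving all $N^{2}$ entries of $H$. Let $\cK_{l}^{z,z^{\prime}}$ be the form
\[
(X,X^{\prime})\mapsto\cK_{l}\big(\eta L(z)^{1/2}XR(z)^{1/2},\ \eta L(z^{\prime})^{1/2}X^{\prime}R(z^{\prime})^{1/2}\big).
\]
We take its operator and Hilbert--Schmidt norms with respect to the inner product $\Tr XX^{\prime\ast}$.

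\begin{theorem}\label{fourth.thm}
Let $k=N\eta=N^{\eps}$ with $\eps>0$ sufficiently small. Then with probability $1-O(k^{-c})$, we have $\|\cK_{l}^{z,z^{\prime}}\|\leq k^{-1}$ for $l=1,2$.
\end{theorem}

The forms live, effectively, on a space of dimension $k^{2}$. We first show that at a much larger scale they are small in \emph{most} directions. We then use the flow to show that the singular vectors at the smaller scale avoid the exceptional directions.

\subsection{Most directions}

Fix a small $\eps_{1}\in(0,c_{0})$, depending only on $\delta$. In this subsection, $N^{\eps}\leq k=N\eta\leq N^{\eps_{1}}$, so that $\Lambda\lesssim k^{-1/2}$.

\begin{lemma}\label{clt.lem}
Fix an edge $(x^{\prime},y^{\prime})$. Average over $e=(x,y)$ with the weights $p_{e}/N$. The moments of degree at most four of $\sqrt{2k}\,(L_{xx^{\prime}},e^{i\theta_{e}}R_{yy^{\prime}})$ are $\prec1$, and they differ from those of two independent standard complex Gaussians by $O(k^{-c})$ in $L^{2}(\PP)$. In particular, $2\eta(L^{2})_{x^{\prime}x^{\prime}}$ and $2\eta(R^{2})_{y^{\prime}y^{\prime}}$ are $1+O(k^{-c})$ in $L^{2}(\PP)$.
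\end{lemma}

\begin{proof}
Let $g=\sqrt{2k}\,(G_{\cdot x^{\prime}},G_{\cdot y^{\prime}})$, a $\mathbb{C}^{2}$-valued function. By Theorem \ref{local.thm}, $g\prec1$ outside a ball of radius $C\log k$ about $x^{\prime}$. For $\eps_{1}$ small, such balls contribute $O(N^{-1/2})$ to our averages, and we ignore them. Let $\mu$ be the stationary average of $bb^{\ast}$ over one class of directed edges.

Take $j=\lceil\tau\log k\rceil$ with $\tau$ small in terms of $\delta$. Resample level $j$ behind one orientation of $e$ and level $j+1$ behind the other, so that both levels lie in the chosen class. By Lemma \ref{resample.lem}, up to errors $\prec C^{j}k^{-1/2}$, the two amplitudes on $e$ are conditionally independent sums of independent, rotation-invariant terms. The coefficients are $O(\rho^{j/2})$, so the conditional moments of degree at most four are Gaussian up to $\prec\rho^{j}$. By (\ref{resample}) and Lemma \ref{mixing.lem}, both conditional covariances are $\mu+O(k^{-c})$ in mean square over $e$. The pair $(g(x),e^{i\theta_{e}}g(y))$ is a unitary transform of the amplitudes. Its conditional moments are therefore close to those of two independent Gaussian vectors of covariance $\mu$.

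For a monomial of degree at most four, let $\Delta_{e}$ be its value on this pair minus its Gaussian expectation, and let $\Delta$ be the average of $\Delta_{e}$. By (\ref{change}), the resampling changes $\mu$ and $\Delta$ by $\prec C^{j}k^{-1/2}$. We may thus replace them by their resampled versions before taking the conditional expectation. It follows that $\E|\Delta|^{2}$, which is the average of $\E\Delta_{e}\bar{\Delta}$, is $O(k^{-c})$.

Finally, by (\ref{ward}) and Theorem \ref{local.thm}, the average of $g(x)g(x)^{\ast}+g(y)g(y)^{\ast}$ is twice the identity, up to $\prec k^{-1/2}$. The case of quadratic monomials then shows that $\mu$ is the identity up to $O(k^{-c})$.
\end{proof}

For a $\cV_{\pm}\times\cV_{\pm}$ matrix $Z$, consider also the Hermitian form $N\sum_{v}|Z_{vv}|^{2}-\|Z\|_{2}^{2}-|\Tr Z|^{2}$. Let $\cK_{3}^{z,z}$ and $\cK_{4}^{z,z}$ be its pullbacks under $Z=\eta L^{1/2}XL^{1/2}$ and $Z=\eta R^{1/2}XR^{1/2}$.

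\begin{lemma}\label{HS.lem}
We have $\E\|\cK_{l}^{z,z}\|_{2}^{2}\lesssim k^{2-c}$ for $l\leq4$, and $\E\|\cK_{l}^{z,z^{\prime}}\|_{2}^{2}\lesssim k^{2-c}$ for $l\leq2$.
\end{lemma}

\begin{proof}
With $e=(x,y)$ and $f=(x^{\prime},y^{\prime})$, the quantity $\eta^{-4}\|\cK_{l}^{z,z}\|_{2}^{2}$ equals, for $l=1,2,3$ respectively,
\begin{gather*}
N^{2}\sum_{e,f}p_{e}p_{f}|L_{xx^{\prime}}R_{yy^{\prime}}|^{2}-2N\sum_{e}p_{e}(L^{2})_{xx}(R^{2})_{yy}+\Tr L^{2}\Tr R^{2},\\
N^{2}\sum_{e,f}p_{e}p_{f}\,e^{2i\theta_{f}}\big(L_{xx^{\prime}}\overline{e^{i\theta_{e}}R_{yy^{\prime}}}\big)^{2},\\
N^{2}\sum_{x,x^{\prime}}|L_{xx^{\prime}}|^{4}-4N\sum_{x}(L^{2})_{xx}^{2}+2(\Tr L^{2})^{2}+2\Tr L^{4}.
\end{gather*}
By Lemma \ref{clt.lem}, the leading terms are $k^{2}\eta^{-4}/4$ times $1-2+1$, $0$, and $2-4+2$. Also $\eta^{4}\Tr L^{4}\lesssim k$. The case $l=4$ is the same as $l=3$.

When $z\neq z^{\prime}$, one factor $L$ and one factor $R$ in each term are evaluated at $z^{\prime}$. By (\ref{twoPoint}), this changes their entries by $O(1/k)$ in root mean square. The entries themselves are $\prec k^{-1/2}$ away from the negligible balls. By Cauchy--Schwarz, $\|\cK_{l}^{z,z^{\prime}}\|_{2}^{2}-\|\cK_{l}^{z,z}\|_{2}^{2}\prec k^{3/2}$.
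\end{proof}

We set $Q=k^{-1}(1+\sum_{l\leq4}\|\cK_{l}^{z,z}\|_{2})$. Then $Q\geq1/k$ and $\E Q\lesssim k^{-c}$.

\subsection{Avoiding a fixed direction}

We run the flow of Section \ref{char.sec}, at a fixed $z$, from $\eta_{0}\leq N^{-1+\eps_{1}}$ to $\eta_{\ast}=k_{\ast}/N$, where $k_{\ast}=N^{\eps}$. For $s\geq0$, let $\eta_{s}=\eta+s$, $G_{s}=(\eta_{s}+\bA)^{-1}$, and $\bR_{s}=(G_{s}+G_{s}^{\ast})/2$. (The symbol $\eta_{0}$ always denotes the starting level.) Let $\mathcal{S}$ consist of $0$ and the numbers $2^{i}\eta_{\ast}\leq1$ with $i\geq0$. For a $\cV\times\cV$ matrix $F$, put
\[
\cY(F)=\sum_{s,s^{\prime}\in\mathcal{S}}\Tr\bR_{s}F\bR_{s^{\prime}}F^{\ast}.
\]
Let $\|Z\|_{\loc}$ be the $\ell^{2}$ norm of the entries of $Z$ on the diagonal and on the edges. Let $\|Z\|_{\circ}$ be the same norm after subtracting from the diagonal its means over $\cV_{+}$ and $\cV_{-}$. Thus
\begin{equation}
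\|Z\|_{\loc}^{2}\lesssim\|Z\|_{\circ}^{2}+N^{-1}(|\Tr Z|^{2}+|\Tr JZ|^{2}).\label{locSplit}
\end{equation}

\begin{lemma}\label{QE.lem}
Simultaneously for all $F$ and all $s,s^{\prime}\in[0,1]$,
\[
\|G_{s}FG_{s^{\prime}}\|_{\loc}^{2}\prec\cY(F)/\eta,\qquad\|G_{s}FG_{s^{\prime}}\|_{\circ}^{2}\prec Q^{1/3}\cY(F)/\eta.
\]
If $\max(s,s^{\prime})\geq N^{-1/4}$, the second bound holds for $\|\cdot\|_{\loc}$ as well.
\end{lemma}

\begin{proof}
A dyadic decomposition of the spectrum of $\bA$ writes $G_{s}$ as a sum of $O(\log N)$ terms $\bR_{u}^{1/2}O_{u}\bR_{u}^{1/2}$, with $u\in\mathcal{S}$, $\eta_{u}\gtrsim\eta_{s}$, and $\|O_{u}\|\lesssim1$. It thus suffices to consider $Z=\bR_{u}^{1/2}X\bR_{u^{\prime}}^{1/2}$ with $\|X\|_{2}=1$ and, say, $u\leq u^{\prime}$.

If $u\geq N^{-1/4}$, then $\|Z\|_{2}^{2}\leq N^{1/2}$. Otherwise $\bR_{u}$ has bounded diagonal, and Cauchy--Schwarz gives $\|Z\|_{\loc}^{2}\lesssim\|X\bR_{u^{\prime}}^{1/2}\|_{2}^{2}\leq1/\eta_{u^{\prime}}$. Since $N^{1/2}\leq Q^{1/3}/\eta$, this proves the first and last claims.

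For $u=u^{\prime}=0$, the definitions of $\cK_{1},\cK_{3},\cK_{4}$ give $N\|Z\|_{\circ}^{2}\lesssim kQ/\eta^{2}$. In general, $\bR_{u}\leq(\eta_{u}/\eta)\bR$. With $\lambda=\eta_{u^{\prime}}/\eta$ and $u\leq N^{-1/4}$, we obtain $\|Z\|_{\circ}^{2}\lesssim\min(\lambda^{2}Q,1/\lambda)/\eta\leq Q^{1/3}/\eta$.
\end{proof}

\begin{lemma}\label{avoid.lem}
There is an event $\Omega$ of probability $1-O(k_{\ast}^{-c})$ with the following properties. Let $F$ and $\phi$ be independent of the Brownian increments; they may depend on the initial phases.
\begin{enumerate}
\item\label{F.point} If $F$ is a $\cV_{+}\times\cV_{-}$ matrix with $\|F\|_{2}\leq1$, then $\E[\Tr(LFRF^{\ast})1_{\Omega}]\prec\eta_{0}^{-2}$ at the final time.
\item\label{v.point} If $\phi$ is a vector supported on one side, with $|\phi|\leq1$ and $\sum_{s\in\mathcal{S}}\phi^{\ast}\bR_{s}\phi\prec1$ initially, then $\phi^{\ast}\bR\phi\,1_{\Omega}\prec1$ at the final time.
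\end{enumerate}
\end{lemma}

\begin{proof}
Stop the flow when $k_{\ast}^{c^{\prime}}\int Q^{1/3}\eta^{-1}dt$ reaches $1$, and let $\Omega$ be the event that this does not happen. For $c^{\prime}$ small, Markov's inequality gives the bound on its probability.

Equation (\ref{sde}) holds for $G_{s}$, with a matrix $E_{s}$ in which $G_{s}$ replaces $G$. For $s\lesssim N^{-1/4}$, Theorem \ref{local.thm} gives $\|E_{s}\|\prec k^{-1/2}$. For larger $s$, we have $\|E_{s}\|/\eta_{s}\lesssim N^{1/2}$. In both cases, the drift of $\bR_{s}$ is bounded by $\bR_{s}$ times a factor $\prec k^{-1/2}/\eta\leq Q^{1/3}/\eta$.

For Point \ref{v.point}, let $\mathsf{v}=\sum_{s}\phi^{\ast}\bR_{s}\phi$, so that $\cY(\phi\phi^{\ast})=\mathsf{v}^{2}$. By (\ref{locSplit}), (\ref{ward}), and Lemma \ref{QE.lem},
\[
d\langle\mathsf{v}\rangle/dt\prec\sum_{s}\|G_{s}\phi\phi^{\ast}G_{s}\|_{\loc}^{2}\prec(Q^{1/3}+k^{-1})\mathsf{v}^{2}/\eta.
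\]
Until the flow is stopped, $\log\mathsf{v}$ therefore has bounded drift and bounded quadratic variation, with overwhelming probability. The exponential martingale inequality gives the claim.

For Point \ref{F.point}, regard $F$ as a block of a $\cV\times\cV$ matrix, and let $\mathsf{y}$ be the supremum over time of the expectation of the stopped process $\cY(F)$. The It\^{o} correction in $d\cY(F)$ is $\lesssim\sum_{s,s^{\prime}}\|G_{s}FG_{s^{\prime}}\|_{\loc}^{2}$. By Lemma \ref{QE.lem}, only the two traces in (\ref{locSplit}) need attention, and only for $s,s^{\prime}\leq N^{-1/4}$. With $\tau(s)=\Tr FG_{s}$, the resolvent identity gives
\[
|\Tr G_{s}FG_{s^{\prime}}|=\frac{|\tau(s)-\tau(s^{\prime})|}{|s-s^{\prime}|},\qquad|\Tr JG_{s}FG_{s^{\prime}}|=\frac{|\tau(s)-\tau(s^{\prime})|}{\eta_{s}+\eta_{s^{\prime}}}.
\]
Both are bounded by the average of $|\partial_{s}\tau|$ over $[s,s^{\prime}]$.

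By the first bound in Lemma \ref{QE.lem}, $\tau(s)$ has quadratic variation at rate $\prec\cY/\eta$, and drift $\prec\sqrt{N/k}\sqrt{\cY/\eta}=\sqrt{\cY}/\eta$. Its change from its initial value therefore has $L^{2}(\PP)$ norm $\prec\sqrt{\mathsf{y}}$, up to the stopping time. Initially, $|\partial_{s}\tau|^{2}\leq\|G_{s}^{2}\|_{2}^{2}\lesssim N\eta_{0}^{-3}$. At all times,
\[
|\partial_{s}^{2}\tau|^{2}\lesssim\|G_{s}FG_{s}\|_{2}^{2}\|G_{s}\|_{2}^{2}\lesssim N\cY/\eta^{3}.
\]
Comparing $\partial_{s}\tau$ with a difference quotient of step $\eta k^{-1/4}$, we get
\[
N^{-1}\E\big[|\partial_{s}\tau|^{2};\text{ not yet stopped}\big]\prec\eta_{0}^{-3}+\mathsf{y}\,k^{-1/2}/\eta.
\]
The other terms in the drift of $\cY$ are removed by the integrating factor $\exp(-k_{\ast}^{c^{\prime}}\int Q^{1/3}\eta^{-1}dt)$, which lies in $[1/e,1]$. Since $\cY\prec\eta_{0}^{-2}$ initially, we conclude that $\mathsf{y}\prec\eta_{0}^{-2}+k_{\ast}^{-1/2}\mathsf{y}$. Point \ref{F.point} follows.
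\end{proof}

We are now in a position to combine the two steps.

\begin{proof}[Proof of Theorem \ref{fourth.thm}]
Write $\eta_{\ast}$ and $k_{\ast}$ for the scale in the theorem. Let $\eta_{1}=N^{-1+\eps_{1}}$ and $\eta_{0}=N^{-\tau}\eta_{1}$, with $\tau$ a small constant depending only on $\delta$. Run the flow from $\eta_{0}$ to $\eta_{\ast}$, and work on the intersection of the events $\Omega$ for $z$ and $z^{\prime}$. Let $\Pi$ be the spectral projection of the \emph{initial} matrix $|\bA(z)|$ onto $[0,\eta_{1}]$, and let $\Pi^{\prime}$ be the one for $z^{\prime}$. These projections are block diagonal.

At the final time, let $Y=\eta_{\ast}L(z)^{1/2}XR(z)^{1/2}$ with $\|X\|_{2}\leq1$, and define $Y^{\prime}$ likewise at $z^{\prime}$. Both forms $\cK_{l}$ are bounded with respect to the norm
\[
\|Y\|_{\sharp}^{2}=N\sum_{e}|Y_{e}|^{2}+\|Y\|_{2}^{2},
\]
and $\|Y\|_{\sharp}\lesssim k_{\ast}$. We first show that $Y$ is close to $\Pi Y\Pi$ in this norm. Initially, $\Tr\Pi^{\perp}\bR\lesssim N\eta_{0}/\eta_{1}=N^{1-\tau}$, by (\ref{count}) at $\eta_{1}$. By Lemma \ref{sde.lem}, the same bound holds in expectation at the final time. Point \ref{v.point} of Lemma \ref{avoid.lem} applies to $\phi=\Pi\delta_{v}$, because $\Pi$ commutes with the initial $\bR_{s}$ and $|\phi|^{2}\lesssim\eta_{1}$. Thus $(\Pi\bR\Pi)_{vv}\prec1$. Writing $Y-\Pi Y\Pi=\Pi^{\perp}Y+\Pi Y\Pi^{\perp}$ and applying Cauchy--Schwarz to each entry, we get
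\[
\|Y-\Pi Y\Pi\|_{\sharp}^{2}\prec N\eta_{\ast}^{2}\Tr\Pi^{\perp}\bR.
\]
The right-hand side is at most $k_{\ast}^{2}N^{-\tau/2}$ with probability $1-O(N^{-\tau/2})$.

It remains to bound $\cK_{l}(\Pi Y\Pi,\Pi^{\prime}Y^{\prime}\Pi^{\prime})$. The phases move by $\prec\sqrt{\eta_{0}}$, so we may use the initial phases in the definition of $\cK_{2}$. Let $(Y_{i})$ be an orthonormal basis of the matrices with $Y_{i}=\Pi Y_{i}\Pi$, chosen from the initial data. There are matrices $F_{i}$, also determined by the initial data, with $|\cK_{l}(Y_{i},\Pi^{\prime}Y^{\prime}\Pi^{\prime})|=|\Tr F_{i}^{\ast}Y^{\prime}|$. Since $\|Y\|_{2}\leq1$,
\begin{equation}
|\cK_{l}(\Pi Y\Pi,\Pi^{\prime}Y^{\prime}\Pi^{\prime})|^{2}\leq\eta_{\ast}^{2}\sum_{i}\Tr L(z^{\prime})F_{i}R(z^{\prime})F_{i}^{\ast}.\label{domination}
\end{equation}
Now $\Pi$ is at most twice the initial matrix $\eta\bR$ evaluated at $\eta=\eta_{1}$, and similarly for $\Pi^{\prime}$. Lemma \ref{HS.lem} therefore gives $\sum_{i}\|F_{i}\|_{2}^{2}\leq(N\eta_{1})^{2}N^{-c\eps_{1}}$, except with probability $O(N^{-c\eps_{1}})$. Apply Point \ref{F.point} of Lemma \ref{avoid.lem} to $F_{i}/\|F_{i}\|_{2}$, with $i$ drawn with probability proportional to $\|F_{i}\|_{2}^{2}$. On the good events, the right-hand side of (\ref{domination}) has expectation $\prec k_{\ast}^{2}N^{2\tau-c\eps_{1}}$.

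Choosing $\tau=c\eps_{1}/4$, we obtain $\|\cK_{l}^{z,z^{\prime}}\|\leq k_{\ast}^{2}N^{-c_{1}}$ with probability $1-O(k_{\ast}^{-c})$, where $c_{1}$ does not depend on $\eps$. The theorem follows for $\eps<c_{1}/3$.
\end{proof}

\section{Adding a spherical matrix\label{cauchy.sec}}

\begin{proposition}\label{cauchy.prop}
Under the hypotheses of Theorem \ref{main.thm}, let $\eta=N^{-1+\eps}$ with $0<\eps<1/2$. The zeros of $\det(H(z)+\eta\cC)$, multiplied by $\sqrt{\kappa_{N}N}$, converge in law to the Ginibre process.
\end{proposition}

We recall some facts about an $n\times n$ spherical matrix $\cC=\Xi_{0}^{-1}\Xi_{1}$. By Krishnapur \cite{Kri}, its eigenvalues are determinantal, with kernel $(1+\zeta\bar{\zeta}^{\prime})^{n-1}$ with respect to $\frac{n}{\pi}(1+|\zeta|^{2})^{-n-1}d^{2}\zeta$. Since $-\cC^{-1}$ is also spherical, the zeros of $\det(1+\zeta\cC/\sqrt{n})$ converge to the Ginibre process.

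Write $\Xi_{0}^{-1}=\sqrt{n}\,W\Sigma W^{\prime}$, where $\Sigma$ is diagonal and decreasing and $W$ is Haar distributed and independent of $\Sigma$. Then
\begin{equation}
\PP(\Sigma_{1}^{2}>\lambda)\leq1/\lambda,\qquad\E\sum_{i>j}\Sigma_{i}^{2}\leq1/j.\label{Sigma}
\end{equation}
The first bound follows from Edelman's formula \cite{Ed}, which says that $\Sigma_{1}^{-2}$ is a standard exponential variable. The second follows from interlacing and the mean of an inverse Wishart matrix, after deleting $j$ rows.

Finally, for a fixed $B$, the terms of $\det(1+\Xi_{1}B)=\sum_{j}\Tr(\wedge^{j}\Xi_{1}\wedge^{j}B)$ are orthogonal in $L^{2}$. The $j$th term is linear in $\wedge^{j}B$, with second moment
\begin{equation}
j!\,\|{\wedge^{j}B}\|_{2}^{2}\leq\min\big(\|B\|_{2}^{2j},\ j!\,(4j)^{-j}\det(1+4jB^{\ast}B)\big).\label{chaos}
\end{equation}

\begin{proof}[Proof of Proposition \ref{cauchy.prop}]
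Put $\zeta=\sqrt{\kappa_{N}N}z$, and work on an arbitrary fixed disk. All limits in this proof are in probability. Let $\mathcal{E}(\zeta)\subset\mathbb{C}^{2N}$ be the range of the block column $\binom{H(z)}{\eta}$. The orthogonal projection onto it is a constant matrix minus $\eta JG$. By (\ref{twoPoint}), this projection is Lipschitz in $\zeta$ for $\|\cdot\|_{2}$, and its distance in operator norm from its value at $0$ tends to zero, uniformly on the disk. Thus $\mathcal{E}(\zeta)$ is the graph over $\mathcal{E}(0)$ of a holomorphic matrix $A(\zeta)=\sum_{j\geq1}A_{j}\zeta^{j}$, with $\sup\|A\|\to0$ and $\sup\|A\|_{2}=O(1)$.

The function $S(z,\eta)-\log\det(1+A^{\ast}A)$ is harmonic. Taking circular means and using Theorem \ref{K.thm}, we find that $\sum_{j}\|A_{j}\|_{2}^{2}\varrho^{2j}\to\varrho^{2}$ for each $\varrho$. Comparing the radii $\varrho$ and $2\varrho$ gives
\begin{equation}
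\|A_{1}\|_{2}\to1,\qquad\|A_{1}\|\to0,\qquad\sum_{j\geq2}\|A_{j}\|_{2}^{2}\varrho^{2j}\to0.\label{linear}
\end{equation}

The zeros in question are those of $\det(\Xi_{0}H+\eta\Xi_{1})$. By the unitary invariance of the $N\times2N$ matrix $(\Xi_{0},\Xi_{1})$, they have the law of the zeros of $\det(1+\Xi_{1}A(\zeta)\Xi_{0}^{-1})$. Averaging over $W$ and using (\ref{Sigma}) and (\ref{linear}), we see that $\|(A(\zeta)-\zeta A_{1})\Xi_{0}^{-1}\|_{2}\to0$ uniformly. Any fixed number of columns of $\sqrt{N}A_{1}W$ are asymptotically orthonormal, and each column has mean square norm $\|A_{1}\|_{2}^{2}$. The singular values of $A_{1}\Xi_{0}^{-1}$ therefore differ from $(\Sigma_{i})$ by $o(1)$ in $\ell^{2}$.

By (\ref{Sigma}), the sequence $(\Sigma_{i})$ is tight in $\ell^{2}$. When the singular values of $B$ are near a fixed compact subset of $\ell^{2}$, the second bound in (\ref{chaos}) is at most a fixed polynomial in $j$ times $4^{-j}$. There, the map $B\mapsto\det(1+\Xi_{1}B)$ is uniformly continuous from $\|\cdot\|_{2}$ to $L^{2}$. Moreover, the law of the function $\zeta\mapsto\det(1+\zeta\Xi_{1}B)$ depends only on the singular values of $B$.

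We can therefore couple our determinant with $\det(1+\zeta\Xi_{1}\Sigma)$, which has the law of $\det(1+\zeta\cC/\sqrt{N})$, so that the difference tends to zero locally uniformly. Both families of holomorphic functions are tight and equal $1$ at the origin. Hurwitz's theorem completes the proof.
\end{proof}

We will also need to compare spherical matrices of different sizes.

\begin{lemma}\label{perturb.lem}
The joint law of $(\det(1+\cC B_{i}))_{i}$ is unchanged if every $B_{i}$ is replaced by $I_{1}B_{i}I_{2}^{\ast}$, where $I_{1}$ and $I_{2}$ are isometries into a larger space. If $\|B-B^{\prime}\|_{2}\leq\epsilon$ and $(1+\|B\|_{2})\epsilon^{1/2}\leq1/2$, then with probability $1-O(\epsilon^{1/2})$,
\[
\frac{\det(1+\cC B^{\prime})}{\det(1+\cC B)}=1+O(\epsilon^{1/4}).
\]
\end{lemma}

\begin{proof}
For the first claim, unitary invariance reduces us to the matrices $B_{i}\oplus0$. In $\det(\Xi_{0}+\Xi_{1}(B_{i}\oplus0))/\det\Xi_{0}$, we then project away from the span of the additional columns of $\Xi_{0}$.

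For the second, put $B_{1}=(1+B^{\ast}B)^{-1}B^{\ast}$. Gaussian regression of $\Xi_{1}$ on $\Xi_{0}+\Xi_{1}B$ gives
\[
(\Xi_{0}+\Xi_{1}B)^{-1}\Xi_{1}=B_{1}+(1+B^{\ast}B)^{-1/2}\cC^{\prime}(1+BB^{\ast})^{-1/2}
\]
with $\cC^{\prime}=\Xi_{0}^{\prime-1}\Xi_{1}^{\prime}$ spherical. The ratio thus equals $\det(1+B_{1}(B^{\prime}-B))\det(1+\cC^{\prime}\Delta)$ for a deterministic $\Delta$ with $\|\Delta\|_{2}\leq2\epsilon$. The first factor is $1+O(\epsilon^{1/2})$. By (\ref{Sigma}), $\|\Delta\Xi_{0}^{\prime-1}\|_{2}^{2}\leq\epsilon$ with probability $1-O(\epsilon^{1/2})$. The first bound in (\ref{chaos}) and Chebyshev's inequality then control the second factor.
\end{proof}

\section{Letting $\eta$ tend to zero\label{zero.sec}}

\subsection{Outline}

It remains to prove Theorem \ref{compare.thm}. We use five scales,
\[
k=N^{\eps}\ll n\ll t\ll k_{1}\ll k_{2},
\]
each a sufficiently large fixed power of the one before, with $n$ an integer. Since the exponents in our estimates do not depend on $\eps$, we may choose $\eps$ last, so that Theorem \ref{fourth.thm} applies at the scale $k_{2}$.

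Fix $m\lesssim k^{6}$ points $z_{i}=O(N^{-1/2})$, and write $H_{i}=H(z_{i})$. Since $p$ is doubly stochastic, $\mathcal{G}$ has a perfect matching, so the $H_{i}$ are almost surely invertible. Let $U$ and $V$ be $N\times n$ matrices with i.i.d.\ complex Gaussian entries of variance $1/N$, independent of each other and of $H$. Define
\[
T_{i}=V^{\ast}H_{i}^{-1}U,\qquad\ell_{i}=\log|\det H_{i}|^{2}.
\]
We think of $(T_{i},\ell_{i})$ as the subspace of $\mathbb{C}^{2n}$ spanned by $\binom{1}{T_{i}}$, together with a volume element. We will show that the joint law of these objects is nearly invariant under rotations of $\mathbb{C}^{2n}$. A suitable rotation turns $\det H_{i}$ into a determinant with spherical noise.

We begin with a crude bound on the inverse. At any scale $\eta$,
\begin{equation}
H^{-1}=\Gamma+\hat{H},\qquad\hat{H}:=H^{-1}\eta L=\eta R^{1/2}H^{-1}L^{1/2},\label{split}
\end{equation}
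and $\|\Gamma\|_{2}\lesssim N/\sqrt{N\eta}$ whenever (\ref{count}) applies.

\begin{lemma}\label{weak.lem}
With probability $1-o(1)$, we have $\|H_{i}^{-1}\|_{2}\leq Nk^{9}$ for all $i$.
\end{lemma}

\begin{proof}
Suppose that $\lambda:=\|H_{i}^{-1}\|_{2}/N>k^{9}$, and use (\ref{split}) with $\eta=k/N$. The entries of $\hat{H}_{i}$ are $O(k\lambda)$. Since $\eta\bR$ increases with $\eta$, Theorem \ref{fourth.thm} at the scale $k_{2}$ applies to $\hat{H}_{i}^{\ast}$. Outside an event of probability $O(k_{2}^{-c})$, it gives $N^{-1}\sum_{e}p_{e}|(\hat{H}_{i})_{yx}|^{2}\geq\lambda^{2}/2$. A fraction $\gtrsim k^{-2}$ of the edges must then have $|(H_{i})_{e}(H_{i}^{-1})_{yx}|\gtrsim k^{9}$.

As a function of $\theta_{e}$, this product has the form $ae^{i\theta_{e}}/(ae^{i\theta_{e}}+b)$, so it is this large with probability $O(k^{-9})$. By Markov's inequality, each $i$ fails with probability $O(k^{-7}+k_{2}^{-c})$.
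\end{proof}

\subsection{The loop equation}

For a smooth function $\Phi(T,\ell)$, let $\partial_{i}\Phi[\,\cdot\,]$ and $\bar{\partial}_{i}\Phi[\,\cdot\,]$ denote the linear and antilinear parts of its differential in $T_{i}$.

\begin{proposition}\label{loop.prop}
Suppose that $\Phi$ vanishes unless $\|T_{i}\|_{2}\leq3t$ for all $i$, and that its derivatives of order at most two are $O(t^{C})$. Then for every fixed $n\times n$ matrix $X$ with $\|X\|\leq2$,
\begin{equation}
\E\sum_{i}\Big(\frac{\partial\Phi}{\partial\ell_{i}}\Tr XT_{i}-\partial_{i}\Phi[T_{i}XT_{i}]-\bar{\partial}_{i}\Phi[X^{\ast}]\Big)=O(1/t).\label{loop}
\end{equation}
\end{proposition}

\begin{proof}
Given $H$, the diagonal entries of $T_{i}$ are independent, and each is at most $3t$ with probability $O(Nt/\|H_{i}^{-1}\|_{2})$. The probability that $\|T_{i}\|_{2}\leq3t$ is therefore bounded by a constant times any fixed power of this ratio. This justifies the integrations by parts below, and it allows us to assume that $\|H_{i}^{-1}\|_{2}\prec Nt$.

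In this proof, $\eta=k_{1}/N$, and $H,G,L,R$ without a subscript are evaluated at $z=0$. Let $Y=\eta^{2}LUXV^{\ast}R$ and $D_{e}=-\sqrt{-1}\,\partial/\partial\theta_{e}$. Since the phases are uniform,
\[
0=\E\sum_{e}Np_{e}D_{e}\Big(\frac{Y_{e}}{H_{e}}\Phi\Big)=\E\,\mathrm{I}+\E\,\mathrm{II},
\]
where the derivative falls on $\Phi$ in $\mathrm{I}$ and on $Y_{e}/H_{e}$ in $\mathrm{II}$.

\emph{The first term.} The linear part of the differential of $\Phi$ with respect to $H_{i}$ is $\Tr(\Psi_{i}\,dH_{i})$, where
\[
\Psi_{i}=\frac{\partial\Phi}{\partial\ell_{i}}H_{i}^{-1}-H_{i}^{-1}U\Phi_{i}V^{\ast}H_{i}^{-1},\qquad\partial_{i}\Phi[\,\cdot\,]=\Tr(\Phi_{i}\,\cdot\,).
\]
Let $\Psi_{i}^{\prime}$ be the corresponding matrix for $\bar{\Phi}$. We have $Y_{e}\prec t^{C}k_{1}/N^{2}$. By (\ref{split}) at the scale $k$, the entries of $H_{i}^{-1}$, $H_{i}^{-1}U$, and $V^{\ast}H_{i}^{-1}$ are $\prec t^{C}$. In particular, $\mathrm{I}\prec t^{C}k_{1}$.

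We may replace $(H_{i})_{e}$ by $H_{e}$ in $D_{e}\Phi$, at a cost $\prec t^{C}k_{1}N^{-1/2}$. We next replace $H_{i}^{-1}$, in $\Psi_{i}$ and $\Psi_{i}^{\prime}$, by the matrix $\hat{H}_{i}$ at the scale $k_{2}$. At that scale the entries of $\Gamma U$ and $V^{\ast}\Gamma$ are $\prec k_{2}^{-1/2}$. The contribution of $\Gamma$ to $D_{e}\ell_{i}$ is $q_{e}-\bar{q}_{e}$, which is also $\prec k_{2}^{-1/2}$. The cost is thus $\prec t^{C}k_{1}k_{2}^{-1/2}$, and $\mathrm{I}$ becomes
\[
\sum_{i}\big(\Tr Y\hat{\Psi}_{i}+\cK_{1}(Y,\hat{\Psi}_{i}^{\ast})-\cK_{2}(Y,\hat{\Psi}_{i}^{\prime\ast})\big).
\]

The matrices $Y$, $\hat{\Psi}_{i}^{\ast}$, and $\hat{\Psi}_{i}^{\prime\ast}$ have the form required by Theorem \ref{fourth.thm} at the scale $k_{2}$. To bound their middle factors, let $\tilde{\eta}=k_{2}/N$ and let $\tilde{L}$ denote $L$ at this scale. We have $\eta^{2}L^{2}\tilde{L}^{-1}\leq\tilde{\eta}\eta L$, so that $\|\tilde{L}^{-1/2}\eta LU\|_{2}^{2}\prec n\tilde{\eta}\eta$, and similarly for $V$. The middle factor of $Y$ thus has Hilbert--Schmidt norm $\prec t^{C}k_{1}/N$. Since $\|\sqrt{\tilde{\eta}}H_{i}^{-1}\tilde{L}_{i}^{1/2}U\|_{2}\prec t^{C}\sqrt{N}$, those of $\hat{\Psi}_{i}^{\ast}$ and $\hat{\Psi}_{i}^{\prime\ast}$ have norm $\prec t^{C}N$. Using the crude bound $t^{C}k_{1}$ on the exceptional event of Theorem \ref{fourth.thm}, we find that the terms $\cK_{l}$ have expectation $O(t^{C}k_{1}k_{2}^{-c})$.

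Finally,
\[
\Tr Y\hat{\Psi}_{i}=\frac{\partial\Phi}{\partial\ell_{i}}\Tr(XV^{\ast}\eta R\hat{H}_{i}\eta LU)-\partial_{i}\Phi\big[(V^{\ast}\hat{H}_{i}\eta LU)X(V^{\ast}\eta R\hat{H}_{i}U)\big].
\]
Let $Z_{i}=\eta G(z_{i})-\eta G$. By (\ref{split}), each of the three matrices standing between $V^{\ast}$ and $U$ differs from $H_{i}^{-1}$ by $\prec N(t\|Z_{i}\|+k_{1}^{-1/2})$ in $\|\cdot\|_{2}$. By (\ref{twoPoint}), we may therefore replace all three products by $T_{i}$. Hence $\E\,\mathrm{I}$ equals the first two terms of (\ref{loop}), up to $O(t^{C}k_{1}^{-c})$.

\emph{The second term.} Regard $UXV^{\ast}$ as the upper right block of a $\cV\times\cV$ matrix, and let $\mathbf{Y}=\eta^{2}GUXV^{\ast}G$, so that $Y_{e}=\mathbf{Y}_{xy}$. Since $D_{e}G=-GJ\bA_{e}G$,
\[
D_{e}(Y_{e}/H_{e})=-G_{xx}\mathbf{Y}_{yy}-G_{yy}\mathbf{Y}_{xx}-(1-2\bar{q}_{e})\mathbf{Y}_{xy}/H_{e}.
\]
By Theorem \ref{local.thm}, the sum of this against $p_{e}$ is $\Tr(-1+E^{\prime}+\bF_{0}^{\ast})\mathbf{Y}$. Here $\|E^{\prime}\|\prec k_{1}^{-1/2}$, and $\bF_{0}$ is the matrix $\bF$ for the weights $w_{e}(0)(1-z(1-2p_{e})/(1-p_{e}))$. Theorem \ref{K.thm}, applied to these weights, gives $\|\eta^{2}G\bF_{0}^{\ast}G\|_{2}\prec\eta\sqrt{N}$. Also $\|\eta^{2}GE^{\prime}G\|_{4}\leq\|E^{\prime}\|\|\eta G\|_{8}^{2}\prec k_{1}^{-1/4}$. The lower left block of $G^{2}$ is $2\Gamma L$. Using (\ref{twoPoint}), we obtain $\mathrm{II}=N\Phi\Tr(XV^{\ast}\mathcal{D}U)$, where $\mathcal{D}$ depends only on the phases and, for every $i$,
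\[
\mathcal{D}=-2\eta^{2}\Gamma(z_{i})L(z_{i})+\Delta_{i},\qquad\E\|\Delta_{i}\|_{4}\lesssim k_{1}^{-c}.
\]

Gaussian integration by parts in $U$ and in $V$ gives
\[
\E\,\mathrm{II}=\frac{1}{N}\E\sum_{i}\bar{\partial}_{i}\Phi[X^{\ast}]\Tr(\mathcal{D}H_{i}^{-\ast})+\E\,\mathcal{R},
\]
where $H_{i}^{-\ast}=(H_{i}^{-1})^{\ast}$. The remainder $\mathcal{R}$ is a sum of $t^{C}$ second derivatives of $\Phi$, each multiplied by an entry of $X$ and an entry of some $N^{-1}U^{\ast}H_{j}^{-\ast}\mathcal{D}H_{i}^{-\ast}V$. Thus
\[
\mathcal{R}\prec t^{C}N^{-1}\sum_{i}\|\mathcal{D}H_{i}^{-\ast}\|\prec t^{C}\sum_{i}(k_{1}^{-1}+\|\Delta_{i}\|).
\]
Moreover,
\[
\Tr(\mathcal{D}H_{i}^{-\ast})=-2\eta\Tr L(z_{i})^{2}+O(\|\Delta_{i}\|_{4}\|H_{i}^{-1}\|_{4/3}).
\]
By (\ref{count}), $\|H_{i}^{-1}\|_{4/3}\lesssim N+k\|H_{i}^{-1}\|\prec t^{2}N$. By Lemma \ref{clt.lem}, $2\eta\Tr L(z_{i})^{2}=N(1+O(k_{1}^{-c}))$ in $L^{2}(\PP)$. So $\E\,\mathrm{II}$ equals the last term of (\ref{loop}), up to $O(t^{C}k_{1}^{-c})$. Our choice of scales makes all the errors $O(1/t)$.
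\end{proof}

To remove the cutoff on the $T_{i}$, we need a tail bound, which the loop equation itself provides.

\begin{corollary}\label{tail.cor}
For each $i$, we have $\PP(t\leq\|T_{i}\|_{2}\leq2t)\lesssim n^{3}/t^{2}$.
\end{corollary}

\begin{proof}
Let $h$ be a smooth decreasing cutoff from $1$ to $0$, vanishing beyond $9t^{2}$, with $-h^{\prime}\gtrsim t^{-2}$ on $[t^{2},4t^{2}]$. Apply (\ref{loop}) at the single point $z_{i}$, with $\Phi=\bar{T}_{ba}h(\|T\|_{2}^{2})$ and $X$ the matrix unit at $(a,b)$. Summing over $a$ and $b$ gives
\[
\E\big[-h^{\prime}\cdot(\|T\|_{4}^{4}+\|T\|_{2}^{2})\big]=n^{2}\E h+O(n^{2}/t).
\]
Now use $\|T\|_{4}^{4}\geq\|T\|_{2}^{4}/n$.
\end{proof}

\subsection{Integrating the symmetry}

\begin{proposition}\label{points.prop}
Let $\eta=k/N$, and let $c_{i}$ be real numbers with $\sum|c_{i}|=O(1)$ and $\sum c_{i}=O(N^{-10})$. For $\varphi\in C_{c}^{\infty}(\mathbb{R})$, uniformly in the $z_{i}$ and $c_{i}$,
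\[
\E\varphi\Big(\sum_{i}c_{i}\log|\det H_{i}|^{2}\Big)-\E\varphi\Big(\sum_{i}c_{i}\log|\det(H_{i}+\eta\cC)|^{2}\Big)\to0.
\]
\end{proposition}

\begin{proof}
Let $\cC_{n}$ be an independent $n\times n$ spherical matrix, on which we condition for the moment. Let $X$ be obtained from $(k/n)\cC_{n}$ by applying $\arctan$ to its singular values. For $0\leq s\leq1$, let $W_{s}(T)$ be the upper block of
\[
\exp\begin{pmatrix}0&sX\\-sX^{\ast}&0\end{pmatrix}\begin{pmatrix}1\\T\end{pmatrix}.
\]
Then $W_{0}(T)=1$ and $W_{1}(T)=\cos(|X^{\ast}|)(1+(k/n)\cC_{n}T)$. Define
\[
u_{i}(s)=\ell_{i}+\log\det\big[W_{s}(T_{i})^{\ast}W_{s}(T_{i})+t^{-4}(1+T_{i}^{\ast}T_{i})\big].
\]
The rotation preserves the Gram matrix $1+T^{\ast}T$. To first order in $s$, it sends
\[
\begin{pmatrix}1\\T\end{pmatrix}\quad\text{to}\quad\begin{pmatrix}1\\T-s(TXT+X^{\ast})\end{pmatrix}(1+sXT).
\]
Hence $\partial_{s}u_{i}$ is the derivative of $u_{i}$ along the vector field
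\begin{equation}
\dot{T}_{i}=-T_{i}XT_{i}-X^{\ast},\qquad\dot{\ell}_{i}=2\re\Tr XT_{i}.\label{field}
\end{equation}
For real $\Phi$, twice the real part of the sum in (\ref{loop}) is exactly the derivative of $\Phi$ along (\ref{field}).

We apply this to $\Phi_{s}=\varphi(\sum c_{i}u_{i}(s))\prod_{i}\chi(\|T_{i}\|_{2}/t)$, where $\chi$ is smooth, equal to $1$ on $[0,1]$, and zero beyond $2$. The regularization $t^{-4}$ bounds the derivatives of $\Phi_{s}$ by $t^{C}$. The derivative of each factor $\chi$ along (\ref{field}) is $O(t)$ and is supported on the event in Corollary \ref{tail.cor}. Therefore
\[
|\E\Phi_{1}-\E\Phi_{0}|\lesssim mn^{3}/t\to0.
\]

By Lemma \ref{weak.lem}, with probability $1-o(1)$ we have $\|T_{i}\|_{2}\leq n^{2}$ for all $i$, so the cutoffs equal $1$. Given $T_{i}$, the matrix $\Xi_{0}+(k/n)\Xi_{1}T_{i}$ is a standard Gaussian matrix times a positive matrix that is at least $1$. By (\ref{Sigma}), with probability $1-o(1)$, the inverses of $\cos|X^{\ast}|$ and of all the $W_{1}(T_{i})$ have norm at most $n^{C}$. The term with $t^{-4}$ may thus be dropped at $s=0$ and at $s=1$. The factor $\det\cos|X^{\ast}|$ does not depend on $i$ and contributes $o(1)$. We have shown that $\sum c_{i}\ell_{i}$ can be replaced by
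\[
\sum_{i}c_{i}\big(\ell_{i}+\log|\det(1+(k/n)\cC_{n}T_{i})|^{2}\big).
\]

It remains to compare $(k/n)T_{i}$ with $\eta H_{i}^{-1}$. Let $I_{\pm}$ be isometries from $\mathbb{C}^{m^{\prime}}$ into $\mathbb{C}^{\cV_{\pm}}$, with $m^{\prime}=m\lceil\sqrt{n}\rceil$, whose ranges contain the top $\lceil\sqrt{n}\rceil$ singular vectors of every $H_{i}^{-1}$. Put $B_{i}=\eta I_{-}^{\ast}H_{i}^{-1}I_{+}$. By Lemma \ref{weak.lem} and (\ref{count}), with probability $1-o(1)$,
\[
\|B_{i}\|_{2}\leq k^{10},\qquad\|\eta H_{i}^{-1}-I_{-}B_{i}I_{+}^{\ast}\|_{2}\lesssim kn^{-1/4}.
\]
The remainder contributes $\prec kn^{-1/4}$ to $(k/n)T_{i}$ as well. The $n\times m^{\prime}$ Gaussian matrices $\sqrt{N/n}\,U^{\ast}I_{+}$ and $\sqrt{N/n}\,V^{\ast}I_{-}$ are within $\prec\sqrt{m^{\prime}/n}$ of isometries $I_{+}^{\prime}$ and $I_{-}^{\prime}$. Hence
\[
\|(k/n)T_{i}-I_{-}^{\prime}B_{i}I_{+}^{\prime\ast}\|_{2}\leq n^{-1/5}.
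\]
Now condition on $H,U,V$, and apply Lemma \ref{perturb.lem} with a union bound over $i$. It allows us to replace the family $\det(1+(k/n)\cC_{n}T_{i})$ by $\det(1+\eta\cC H_{i}^{-1})=\det(H_{i}+\eta\cC)/\det H_{i}$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{compare.thm}]
Let $\eta=k/N$ and $u(\zeta)=\log|\det H(\zeta/\sqrt{N})|^{2}$, so that the linear statistic of the zeros is $\frac{1}{4\pi}\int u\,\Delta\psi$. We approximate this integral by a Riemann sum $\sum c_{i}u(\zeta_{i})$ over an independently and uniformly shifted square lattice of mesh $k^{-3}$. There are $m\lesssim k^{6}$ points.

Suppose that $\psi$ is supported in $\{|\zeta|<\varrho\}$. We have $u\leq S(\zeta/\sqrt{N},\eta)\lesssim N$. By Lemma \ref{weak.lem} and (\ref{count}), with probability $1-o(1)$, we have $u(0)\geq-N^{2}$ and $S(0,\eta)-u(0)\lesssim k\log N$. By Theorem \ref{K.thm}, the mean of $S$ over $|\zeta|=4\varrho$ is $S(0,\eta)+O(1)$. Jensen's formula then shows that there are at most $k^{2}$ zeros in $\{|\zeta|<3\varrho\}$. On $\{|\zeta|<2\varrho\}$, the function $u$ is thus a sum of at most $k^{2}$ logarithmic poles and a harmonic function bounded by $N^{C}$.

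By Poisson summation, the error for the harmonic part is smaller than any power of $1/N$, and so is $\sum c_{i}$. For each pole, the integrand has bounded $W^{1,1}$ norm, so the expected error is $O(k^{-3})$. The total error therefore tends to zero in probability.

The same argument applies to $\tilde{u}=\log|\det(\Xi_{0}H+\eta\Xi_{1})|^{2}$, which differs from $\log|\det(H+\eta\cC)|^{2}$ by a constant. Indeed, at each point $\tilde{u}-S$ has the law of $\log|\det\Xi_{0}|^{2}$. So $\tilde{u}(0)\geq-N^{2}$ with probability $1-o(1)$, and by Theorem \ref{K.thm} the expected number of zeros in a fixed disk is $O(1)$. Applying Proposition \ref{points.prop} to the two Riemann sums completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.thm}]
By Lemma \ref{xi.lem}, we may pass to a subsequence along which $\kappa_{N}$ has a positive limit. Theorem \ref{compare.thm} and Proposition \ref{cauchy.prop} show that every smooth, compactly supported linear statistic of $\{\sqrt{\kappa_{N}N}z_{j}\}$ converges in law to that of the Ginibre process. This is equivalent to convergence in law for the vague topology.
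\end{proof}

\end{document}
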